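# The Picard group of the $L_2^f$-local category

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that at every prime $p\ge 5$ each invertible $L_2^f$-local spectrum is a sphere, so that $\mathrm{Pic}(L_2^f\mathrm{Sp})=\mathbb Z$. Thus the theorem of Hovey and Sadofsky on invertible $E(2)$-local spectra survives the failure of the telescope conjecture. The main ingredient is a gap theorem: the fiber of $L_2^fS\to L_2S$ has no homotopy in degrees $-1$ through $2p-5$. We detect this fiber in the algebraic $K$-theory of the $K(1)$-local sphere, find the gap by trace methods, and pass to invertible spectra by Galois descent.

## 1. Introduction

Chromatic homotopy theory has two localizations at each prime $p$ and height $n$. The functor $L_n$, localization at Johnson–Wilson theory $E(n)$, is governed by formal groups and is in principle computable. The finite localization $L_n^f$, which kills the finite spectra of type at least $n+1$, is the one that sees periodic families in the stable stems. Ravenel's telescope conjecture asserted that the two agree. This holds for $n\le1$ by work of Mahowald and Miller, but Burklund, Hahn, Levy and Schlank [BHLS] disproved it for all $n\ge 2$. As a result, even the most basic invariants of $L_n^f\mathrm{Sp}$ have to be determined anew.

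One such invariant is the Picard group, whose study in this subject goes back to Hopkins, Mahowald and Sadofsky [HMS]. Hovey and Sadofsky [HSa] proved that $\mathrm{Pic}(L_n\mathrm{Sp})=\mathbb Z$ when $2p-2>n^2+n$. Their proof rests on the sparseness of the $E(n)$-based Adams spectral sequence, which is blind to the difference between $L_n^f$ and $L_n$.

On the telescopic side the known results are lower bounds. Invertible $T(n)$-local spectra are constructed in [CSY] and [Ke]. It is announced in [BHLS, §1.5], as joint work with Carmeli and Yanovski, that the kernel of $\mathrm{Pic}(\mathrm{Sp}_{T(n)})\to\mathrm{Pic}(\mathrm{Sp}_{K(n)})$ is infinite for $n\ge2$. This leaves the following question.

**Question.** Let $n\ge2$ and let $p$ be large. Is every invertible $L_n^f$-local spectrum a sphere?

In view of the announcement just quoted, one might expect a negative answer. At height two the answer is positive, in the full range of the Hovey–Sadofsky theorem.

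**Theorem A.** *For $p\ge5$, the Picard group of $L_2^f\mathrm{Sp}$ is infinite cyclic, generated by $\Sigma L_2^fS$.*

To our knowledge, no Picard group of a telescopic category had been determined at a height where the telescope conjecture fails. In concrete terms, Theorem A implies that a finite $p$-local spectrum with one-dimensional $K(2)$-homology is a sphere modulo finite spectra of type at least $3$ (Corollary 7.1.1).

The theorem has an additive counterpart, which is our main computation. Let
$$J=\mathrm{fib}(L_2^fS\to L_2S).$$
The failure of the telescope conjecture at height two is the statement that $J\neq0$.

**Theorem B.** *For $p\ge5$, we have $\pi_iJ=0$ for $-1\le i\le 2p-5$. Consequently $\pi_iL_2^fS\to\pi_iL_2S$ is an isomorphism for $0\le i\le 2p-5$.*

For instance, $\pi_0L_2^fS=\mathbb Z_{(p)}$. We reach $J$ through algebraic $K$-theory.

**Theorem C.** *For $p\ge5$ and any spectrum $P$, the unit map*
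$$\pi_*(J\otimes P)\to\pi_*\big(J\otimes P\otimes K(L_{K(1)}S)\big)$$
*is injective.*

The closest earlier result is the theorem of Devalapurkar, Hahn, Lee and Yuan [DHLY] that $L_{T(2)}K(L_{K(1)}S)$ is descendable in $T(2)$-local spectra. It gives a horizontal vanishing line in the associated Adams spectral sequence. To transport a gap we need more, namely that the homotopy of $J\otimes P$ is detected in filtration zero. This is what Theorem C provides.

The gap arises as follows. We identify $J\otimes K(L_{K(1)}S)$ with the $L_2^f$-localization of a highly connective spectrum, a relative term in topological cyclic homology. The cofiber of the localization map is then shown to lie in degrees at most $-2$. The identification uses the $K(1)$-local fiber square of Devalapurkar and Raksit [DR], and the bound uses the Segal conjecture of Lee and Levy [LL].

To deduce Theorem A we use descent for Picard spectra, as developed by Mathew and Stojanoska [MS], together with their technique of comparing the Picard spectrum of a ring with the ring itself in high filtration. In our situation every class has infinite filtration, because it dies in a $\mathbb Z_p$-tower of Galois extensions. The Bousfield–Kuhn functor then turns the comparison into an equivalence (Comparison Tool 3.2.2), and the obstruction to trivializing an invertible spectrum lands in degree $-1$, just inside the gap.

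We make no claim at the primes $2$ and $3$, or at heights above two.

**Conventions.** We fix $p\ge5$. Spectra are $p$-local, and $\otimes$ is the ordinary smash product. A spectrum is *$b$-truncated* if its homotopy vanishes above degree $b$. We write $\mathbb 1=L_{T(2)}S$ and $G_k=\mathbb Z/p^k$. The circle group is $\mathbb T$, and its standard character is $\lambda$. The functors $\mathrm{THH}$, $\mathrm{TC}$ and $(-)^{t\mathbb T}$ are $p$-completed. For a bounded below cyclotomic spectrum $Y$ we use the formulas of [NS],
$$Y^{t\mathbb T}\simeq (Y^{tC_p})^{h\mathbb T},\qquad \mathrm{TC}(Y)=\mathrm{fib}(\varphi-\mathrm{can}\colon Y^{h\mathbb T}\to Y^{t\mathbb T}).$$

# Part I. Generalities

## 2. Recollections

### 2.1. Finite localization

The localizations $L_1=L_1^f$, $L_2$ and $L_2^f$ are smashing. A spectrum $X$ is *monochromatic* if it is $L_2^f$-local and $L_1X=0$. In that case $X\otimes-$ inverts $T(2)$-equivalences, and $X$ is functorially recovered from $L_{T(2)}X$. The spectrum $J$ is monochromatic. We also use the consequence of the nilpotence theorem [HSm] that a $K(n)$-acyclic ring spectrum is $T(n)$-acyclic.

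Let $V=V(2)$ be the Smith–Toda complex. It has type $3$, and its top cell is in dimension $d=2p^2+2p-1$. Write $C^fY=\mathrm{fib}(Y\to L_2^fY)$. The next lemma is a quantitative form of an argument from [MR] and [HW].

**Lemma 2.1.1.** *If $V\otimes Y$ is $b$-truncated, then $C^fY$ is $(b-d)$-truncated.*

*Proof.* The spectrum $C^fS$ is a filtered colimit of duals $F$ of generalized Moore spectra of type $3$ [HSt, §7]. Each $F$ has cells in dimensions $\le0$. By the thick subcategory theorem, $F\otimes Y$ is bounded above. If it is nonzero, let $t$ be the degree of its top homotopy group, which is $p$-power torsion. Then
$$\pi_{t+d}(V\otimes F\otimes Y)=\pi_t(F\otimes Y)[p]\ne0.$$
Since $F\otimes V\otimes Y$ is $b$-truncated, $t\le b-d$. ∎

### 2.2. The $K$-theory of the $K(1)$-local sphere

Let $\ell$ be the $p$-complete connective Adams summand, with $\mathbb Z$ acting through $\psi^{1+p}$. The $K(1)$-localization of $\ell^{h\mathbb Z}$ is $L_{K(1)}S$. Put
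$$\Lambda_k=L_{T(2)}\mathrm{TC}(\ell^{hp^k\mathbb Z}),\qquad \Lambda=\Lambda_0.$$
These form a tower of $\mathbf E_\infty$-rings with compatible $G_k$-actions. Let $\mathbb 1[\omega]$ be the infinite $p$-cyclotomic extension of $\mathbb 1$ constructed in [CSY]. It is the $T(2)$-local colimit of faithful $(\mathbb Z/p^k)^\times$-Galois extensions of $\mathbb 1$.

**Theorem 2.2.1.**

1. ([LMMT], [CMNN2]) *The functor $L_{T(2)}K$ inverts $T(1)\oplus T(2)$-equivalences of ring spectra.*
2. ([Le], [CMNN2]; see [BHLS, §1.2]) *There are natural equivalences $\Lambda_k\simeq L_{T(2)}K(L_{K(1)}\ell^{hp^k\mathbb Z})$ and $\Lambda_k\simeq\Lambda_{k+1}^{hC_p}$. The $T(2)$-local colimit of the $\Lambda_k$ is $L_{T(2)}\mathrm{TC}(\ell)\simeq L_{T(2)}K(\ell)$.*
3. ([BMCSY]; see [BHLS, §1.2]) *We have $L_{T(2)}(\Lambda\otimes\mathbb 1[\omega])\simeq L_{T(2)}K(KU_p)$. The coassembly map $\Lambda\to L_{T(2)}\mathrm{TC}(\ell)^{h\mathbb Z}$ is a $K(2)$-equivalence.*
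4. ([HRW]) *The spectrum $T(2)\otimes\mathrm{TC}(\ell)$ is $K(2)$-local. Hence $J\otimes\mathrm{TC}(\ell)=0$.*

### 2.3. Cochains on the circle

Let $U=\mathrm{THH}(S_p^{B\mathbb Z})$, and write $C^0$ for continuous functions. The following description is from [BHLS, §§3–4]; see also [LL].

**Theorem 2.3.1.**

1. *The ring $U$ is $(-1)$-connective, with $\pi_0U=C^0(\mathbb Z_p,\mathbb Z_p)$ and $\pi_{-1}U=C^0(\mathbb Z_p,\mathbb Z_p)\zeta$. Moreover $\pi_*(\mathbb F_p\otimes U)=C^0(\mathbb Z_p,\mathbb F_p)\{1,\zeta\}$. The natural $\mathbb T$-equivariant map $U\to S_p^{LB\mathbb Z}$ to cochains on the free loop space restricts functions to the set $\mathbb Z$ of winding numbers.*
2. *Let $e_j\in\pi_0U$ be the indicator function of $p^j\mathbb Z_p$. Then $\varphi(e_j)=\mathrm{can}(e_{j+1})$ in $\pi_0U^{tC_p}$.*
3. *For $B=\ell$, or $B=\mathbb Z_p$ with the trivial action, coassembly induces a $p$-adic equivalence $\mathrm{colim}_j\,e_j\mathrm{THH}(B^{h\mathbb Z})\to\mathrm{THH}(B)^{h\mathbb Z}$.*

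Since $e_0=1$, part (2) shows that $((1-e_1)U)^{tC_p}=0$.

## 3. Relative Picard spectra

### 3.1. The logarithm

For an $\mathbf E_\infty$-ring $R$, let $\mathfrak{pic}(R)$ be the Picard spectrum of the category of all $R$-modules. We use three facts from [MS, §2]. The Picard space commutes with limits of symmetric monoidal $\infty$-categories. The functor $R\mapsto\mathfrak{pic}(R)$ commutes with filtered colimits. Finally, $\Omega^{\infty+2}\mathfrak{pic}(R)\simeq\Omega^{\infty+1}R$ naturally in $R$.

**Definition 3.1.1.** For an $L_2^f$-local $\mathbf E_\infty$-ring $R$, set
$$\mathfrak g(R)=\mathrm{fib}\big(\mathfrak{pic}(R)\to\mathfrak{pic}(L_2R)\big).$$

There is a natural equivalence of pointed spaces
$$\Omega^{\infty+2}\mathfrak g(R)\simeq\Omega^{\infty+1}(J\otimes R).\tag{3.1}$$
The next argument is the one used for the discrepancy spectrum in [AHR].

**Proposition 3.1.2.** *There is a natural equivalence $L_2^f\tau_{\ge2}\mathfrak g(R)\simeq\Sigma J\otimes R$. Moreover, $C^f\tau_{\ge2}\mathfrak g(R)$ is $b$-truncated for some $b$ independent of $R$.*

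*Proof.* Put $\mathfrak h=\tau_{\ge2}\mathfrak g(R)$. By (3.1), its homotopy groups are $p$-power torsion. Applying the Bousfield–Kuhn functors [Ku2] to (3.1) gives natural equivalences $L_{T(i)}\mathfrak h\simeq L_{T(i)}(\Sigma J\otimes R)$ for $i=1,2$. The case $i=1$ shows that $L_2^f\mathfrak h$ is monochromatic, and the case $i=2$ then identifies it.

Choose $m$ such that $\Sigma^mV^\vee$ is the suspension spectrum of a finite pointed complex $Z$. Mapping $Z$ into (3.1) gives
$$\Omega^{\infty+m+2}(V\otimes\mathfrak h)\simeq\Omega^{\infty+m+1}(V\otimes J\otimes R)\simeq *.$$
Thus $V\otimes\mathfrak h$ is $(m+1)$-truncated, and Lemma 2.1.1 applies. ∎

### 3.2. Comparison along a tower

By a *tower* we mean a sequence $Y_0\to Y_1\to\cdots$ in which $G_k$ acts on $Y_k$ and each map is equivariant for $G_{k+1}\to G_k$.

**Lemma 3.2.1.** *If $\{Y_k\}$ is a tower of $b$-truncated spectra with $\mathrm{colim}\,Y_k=0$, then $\mathrm{colim}\,Y_k^{hG_k}=0$.*

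*Proof.* In each total degree, the homotopy fixed point spectral sequences have a number of terms bounded independently of $k$. We may therefore pass to the colimit. The resulting $E_2$-term is the continuous cohomology of $\mathbb Z_p$ with coefficients in $\mathrm{colim}\,\pi_*Y_k=0$. ∎

**Comparison Tool 3.2.2.** *Let $\{R_k\}$ be a tower of $L_2^f$-local $\mathbf E_\infty$-rings with $\mathrm{colim}\,J\otimes R_k=0$. Then*
$$\mathrm{colim}_k\ \mathfrak g(R_k)^{hG_k}\simeq\mathrm{colim}_k\ \Sigma(J\otimes R_k)^{hG_k}.$$

*Proof.* The ring $\mathrm{colim}\,R_k$ is $L_2$-local, so $\mathrm{colim}\,\mathfrak g(R_k)=0$. Hence all three towers in
$$\mathfrak g(R_k)\leftarrow\tau_{\ge2}\mathfrak g(R_k)\to\Sigma J\otimes R_k$$
have zero colimit. The fibers of both maps are uniformly truncated, by Proposition 3.1.2. Apply Lemma 3.2.1 to these fibers. ∎

# Part II. Computational tools

## 4. Detection by the circle Tate construction

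In this section we prove Theorem C. We show that the homotopy of $J$ is detected in $\mathbb 1^{t\mathbb T}$, formed for the trivial action, and that this ring receives a map from $\Lambda$ after $T(2)$-localization.

### 4.1. A map out of $K$-theory

The following construction uses Yuan's method [Y] of mapping $K$-theory to a Tate construction.

**Lemma 4.1.1.** *There is a ring map $\Lambda\to L_{T(2)}(\mathbb 1^{t\mathbb T})$.*

*Proof.* Let $E=(\tau_{\ge0}\mathbb 1)^{tC_p}$. Kuhn's theorem [Ku1] says that $\mathbb 1^{tC_p}$ is $T(2)$-acyclic. So is $(\tau_{<0}\mathbb 1)^{tC_p}$, because the homotopy orbits and fixed points of a bounded above spectrum are $T(2)$-acyclic. Hence $E$ is $T(2)$-acyclic. By Theorem 2.2.1(1), the unit of $L_{K(1)}E$ gives a ring map
$$\Lambda\to L_{T(2)}K(L_{K(1)}E)\simeq L_{T(2)}K(E).$$

The $\mathbf E_\infty$-ring $E$ has an action of $\mathbb T/C_p\cong\mathbb T$. By the universal property of $\mathrm{THH}$, its identity extends to an equivariant map $\mathrm{THH}(E)\to E$. We obtain ring maps
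$$K(E)\to\mathrm{THH}(E)^{h\mathbb T}\to E^{h\mathbb T}\simeq(\tau_{\ge0}\mathbb 1)^{t\mathbb T}\to\mathbb 1^{t\mathbb T}.\qquad∎$$

### 4.2. Classes that die in a Galois tower

**Proposition 4.2.1.** *Let $\{R_k\}$ be a tower of $T(2)$-local $\mathbf E_\infty$-rings in which each $R_k$ is a faithful $T(2)$-local $G_k$-Galois extension of $R_0$. Let $X$ be a monochromatic $R_0$-module with $\mathrm{colim}\,X\otimes_{R_0}R_k=0$. Then $\pi_*X\to\pi_*(X\otimes\mathbb 1^{t\mathbb T})$ is injective.*

*Proof.* Embed $G_k$ in $\mathbb T$ by $1\mapsto e^{2\pi i/p^k}$, and let $\lambda_k$ be the restriction of $\lambda$. There are unital maps
$$\epsilon_k\colon\mathbb 1^{h\mathbb T}\to\mathbb 1^{hG_k}\to R_k^{hG_k}=R_0.$$
Let $\sigma_k\colon\Sigma\mathbb{CP}^\infty_+\to R_0$ be the composite of $\epsilon_k$ with the norm map.

Suppose that $x\in\pi_*X$ lies in the kernel. Then $x\otimes1\in\pi_*(X\otimes\mathbb 1^{h\mathbb T})$ is the norm of a class $w\in\pi_*(X\otimes\Sigma\mathbb{CP}^m_+)$, for some finite $m$. Applying $\epsilon_k$ and the module structure gives
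$$x=\sigma_k\cdot w\quad\text{for every }k.\tag{4.1}$$
We will show that the right side vanishes for large $k$.

By Galois descent, $\mathcal L_j=(R_j\otimes S^{\lambda_j})^{hG_j}$ is an invertible $T(2)$-local $R_0$-module. It has an Euler class $a_j\colon R_0\to\mathcal L_j$. The unit circle of $\lambda_j$ is $\mathbb R/p^j\mathbb Z$, so the cofiber of the dual map $a_j^\vee\colon\mathcal L_j^\vee\to R_0$ is $R_j^{h\mathbb Z}$. The hypothesis gives $\mathrm{colim}_j\,X\otimes_{R_0}R_j^{h\mathbb Z}=0$. Hence, for some $j$, the class $w$ lifts along $a_j^\vee$ to
$$w'\in\pi_*(X\otimes_{R_0}\mathcal L_j^\vee\otimes\Sigma\mathbb{CP}^m_+).$$
Fix this $j$, and choose $r$ with $p^rw'=0$. By (4.1), $x$ is the pairing of $w'$ with the map $a_j\sigma_k\colon\Sigma\mathbb{CP}^m_+\to\mathcal L_j$. It suffices to show that this map is divisible by $p^r$ for some $k$.

Let $k\ge j$ and $q=p^{k-j}$. The restriction of the character $\lambda^q$ to $G_k$ is the inflation of $\lambda_j$. By naturality of the norm, $a_j\sigma_k$ therefore factors as
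$$\Sigma\mathbb{CP}^m_+\xrightarrow{\ \Sigma z_q\ }\Sigma(S^{\lambda^q})_{h\mathbb T}\to(\mathbb 1\otimes S^{\lambda^q})^{h\mathbb T}\to(R_k\otimes S^{\lambda_j})^{hG_k}=\mathcal L_j,$$
where $z_q$ is the zero section. Now $(S^{\lambda^q})_{h\mathbb T}$ is the cofiber of $BC_{q+}\to B\mathbb T_+$. The colimit of these cofibers over $q$ vanishes modulo $p$. Since $\mathbb{CP}^m$ is finite, the reduction of $z_q$ modulo $p^r$ is null for large $q$. Thus $z_q$ is divisible by $p^r$, and $x=0$. ∎

### 4.3. The cyclotomic tower

To apply this to $J$, we need a Galois tower in which $J$ dies. The next statement also follows from the descendability theorem of [DHLY], to which it should be credited. We give a direct proof.

**Proposition 4.3.1.** $J\otimes\mathbb 1[\omega]=0$.

*Proof.* Let $X=J\otimes\mathbb 1[\omega]$. Since $K(KU_p)$ is a $K(\ell)$-module, Theorem 2.2.1 gives $X\otimes\Lambda=0$. Hence $X\otimes\mathbb 1^{t\mathbb T}=0$ by Lemma 4.1.1.

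We use two results of [BCSY]. First, classifying spaces of finite $p$-groups are affine for $T(2)$-local spectra. In particular the rings
$$R_j=L_{T(2)}\mathrm{colim}_k\,\mathbb 1^{B(p^j\mathbb Z/p^k\mathbb Z)}$$
form a tower as in Proposition 4.2.1. Second, the Fourier transform is a $T(2)$-local equivalence
$$\mathbb 1[\omega]\otimes BA_+\simeq\mathbb 1[\omega]^{BA^*},$$
natural in the finite abelian $p$-group $A$. Here $A^*$ is the Pontryagin dual.

Working $T(2)$-locally, let $I$ be the fiber of
$$R_0\to\mathrm{colim}_j\,R_j^{h\mathbb Z}=\mathbb 1^{B\mathbb Z}.$$
This map is restriction along the homomorphisms $\mathbb Z\to G_k$. After base change to $R_\infty=\mathrm{colim}\,R_k$ it becomes $R_\infty\to\mathrm{colim}_j\,R_\infty^{B(p^j\mathbb Z)}$, which is an equivalence modulo $p$. Thus Proposition 4.2.1 applies to $X\otimes I$, and shows that $X\otimes I=0$. Applying the Fourier transform to the groups $p^{-k}\mathbb Z/\mathbb Z$, we obtain
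$$X\otimes\mathbb{CP}^\infty_+\simeq X\otimes R_0\simeq X\otimes\mathbb 1^{B\mathbb Z}\simeq X\oplus\Sigma^{-1}X.$$
By naturality, the self-map $[2]$ of $\mathbb{CP}^\infty$ induced by squaring on $\mathbb T$ acts by $1$ on the first summand and by $2$ on the second. So $1-2[2]$ acts by $-1$ and $-3$, hence invertibly.

Let $\sigma\colon\Sigma\mathbb{CP}^\infty_+\to S^{h\mathbb T}\to S$ be the circle transfer. The norm for $\mathbb T$ is the composite of the norms for $C_2$ and $\mathbb T/C_2$, and the norm for $C_2$ has degree $2$ on $S$. Therefore $\sigma=2\,\sigma\circ[2]$. It follows that $X\otimes\sigma$ is zero on homotopy groups. On the other hand, $X\otimes\sigma$ is split surjective, because $X\otimes\mathbb 1^{t\mathbb T}=0$. Hence $X=0$. ∎

*Proof of Theorem C.* The $\mathbb F_p^\times$-fixed points of the finite cyclotomic extensions form a tower of faithful $G_k$-Galois extensions of $\mathbb 1$. Its $T(2)$-local colimit is a retract of $\mathbb 1[\omega]$. By Propositions 4.3.1 and 4.2.1, $\pi_*(J\otimes P)$ injects into $\pi_*(J\otimes P\otimes\mathbb 1^{t\mathbb T})$. By Lemma 4.1.1, this map factors through $\pi_*(J\otimes P\otimes\Lambda)$. ∎

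## 5. Integral Tate vanishing

### 5.1. The tower $\{\Lambda_k\}$

Comparison Tool 3.2.2 involves homotopy fixed points formed in spectra. To evaluate them we need Tate constructions to vanish outright, and not merely $T(2)$-locally. As in [CMNN1], we reduce this to a rational statement by means of the May nilpotence theorem.

**Proposition 5.1.1.** *For every $k\ge0$ we have $\Lambda_{k+1}^{tH}=0$, where $H=p^k\mathbb Z/p^{k+1}\mathbb Z$.*

*Proof.* Put $\Gamma=p^{k+1}\mathbb Z$. In this proof $U$ denotes $\mathrm{THH}(S_p^{B\Gamma})$, and we identify $\Gamma$ with $\mathbb Z$ when using Theorem 2.3.1. The group $H$ acts by translation on $B\Gamma=\mathbb R/\Gamma$, and there is an equivariant ring map $\mathrm{TC}(U)\to\Lambda_{k+1}$.

Write $U=U'\times U''$ with $U''=e_1U$. Since $(U')^{tC_p}=0$, there is an equivariant fiber sequence
$$\mathrm{TC}(U'')\to\mathrm{TC}(U)\to(U')^{h\mathbb T},\tag{5.1}$$
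whose second map is a map of $\mathbf E_\infty$-rings.

*Step 1: $\mathrm{TC}(U'')^{tH}=0$.* Let $t,s\in H^2(B(\mathbb T\times H);\mathbb F_p)$ be the Euler classes of the standard characters of the two factors. The component of $LB\Gamma$ of winding number $w$ is equivariantly a circle, whose Euler class is $s+wt$.

By Theorem 2.3.1(1), the $E_2$-term for $(\mathbb F_p\otimes U)^{h(\mathbb T\times H)}$ injects into the $E_2$-term for the cochains on $LB\Gamma$. Hence $d_2\zeta=\pm(s+wt)$, where $w$ now denotes the identity function of $\mathbb Z_p$. On $U''$ the function $w$ vanishes modulo $p$. The spectral sequence has only two rows, and $s$ lies in the highest filtration of its degree. Therefore
$$s=0\in\pi_{-2}(\mathbb F_p\otimes U'')^{h(\mathbb T\times H)}.$$

The class $s$ is invertible in Tate cohomology for $H$. So $(-)^{tH}$ kills every $H$-equivariant module over $(\mathbb F_p\otimes U'')^{h\mathbb T}$. In particular it kills both $(\mathbb F_p\otimes U'')^{h\mathbb T}$ and $(\mathbb F_p\otimes U'')^{t\mathbb T}$, and hence kills
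$$\mathrm{TC}(\mathbb F_p\otimes U'')\simeq\mathbb F_p\otimes\mathrm{TC}(U'').$$
Here $\mathbb F_p$ has the trivial cyclotomic structure. The equivalence holds because $\mathbb F_p$ has finite type, while $\mathrm{TC}$ is exact and lowers connectivity by at most one.

Finally, $\mathrm{TC}(U'')$ is bounded below. Filtering $S/p$ by its Postnikov tower shows that $(\mathrm{TC}(U'')/p)^{tH}=0$. Since $\mathrm{TC}(U'')^{tH}$ is $p$-complete [NS, Lemma I.2.9], it vanishes.

*Step 2: the map $\pi_0(U')^{h\mathbb T}\to\pi_0U'=C^0(\mathbb Z_p^\times,\mathbb Z_p)$ is an isomorphism.* The norm identifies $(U')^{h\mathbb T}$ with the $p$-completion of $\Sigma U'_{h\mathbb T}$. Thus it identifies $\pi_0(U')^{h\mathbb T}$ with $\pi_{-1}U'$. The map in question becomes Connes' operator $f\zeta\mapsto\pm wf$, as one computes on $LB\Gamma$. This is bijective because $w$ is a unit on $\mathbb Z_p^\times$.

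*Step 3: a class that becomes trivial in $\Lambda_{k+1}$.* For a $p$-complete $\mathbf E_\infty$-ring $R$, let $\mathcal D(R)$ be the category of dualizable $p$-complete $R$-modules. Both $\mathcal D(R)$ and $\mathrm{Perf}(R)$ contain the thick subcategory generated by $R/p$, and $p$ is invertible on both quotients. They therefore have the same $p$-complete $\mathrm{THH}$. This gives a natural trace $K(\mathcal D(R))\to\mathrm{TC}(R)$.

Recall also that $(-)^{h\Gamma}$ is a symmetric monoidal equivalence from $p$-complete spectra with a $\Gamma$-action that is locally unipotent modulo $p$ to $p$-complete $S_p^{B\Gamma}$-modules [BHLS, Appendix A].

The generator of $\Gamma$ acts on $v_1\in\pi_{2p-2}\ell$ by a scalar $c\in1+p\mathbb Z_p$ with $c\ne1$. Let $S_p(c)$ be the sphere on which it acts by $c$, and let $\chi\in\pi_0\mathrm{TC}(U)$ be the class of $S_p(c)^{h\Gamma}$. The image of $\chi$ in $\pi_0U$ is the trace of monodromy, $w\mapsto c^{\pm w}$. By Step 2,
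$$1-\chi\ \text{ maps to }\ p^r\cdot(\text{unit})\ \text{ in }\ \pi_0(U')^{h\mathbb T},\qquad r=v_p(c-1).\tag{5.2}$$

On the other hand, $v_1$ gives an equivariant cofiber sequence
$$\Sigma^{2p-2}\ell(c)\to\ell\to\mathbb Z_p.$$
So the image of $1-\chi$ in $\pi_0\mathrm{TC}(\ell^{h\Gamma})$ is the class of the module $\mathbb Z_p^{B\Gamma}$. This module is the value at $\mathbb Z$ of an exact functor $\mathrm{Perf}(\mathbb Z)\to\mathcal D(\ell^{h\Gamma})$, and $K(\mathbb Z)$ is $T(2)$-acyclic [Mi]. Hence $1-\chi$ maps to zero in $\pi_0\Lambda_{k+1}$.

*Step 4: conclusion.* For an $\mathbf E_\infty$-ring $R$ with an $H$-action, the Tate diagonal and the equivariant multiplication give a natural ring map
$$\mathrm{Fr}\colon R\to(R^{\otimes H})^{tH}\to R^{tH}.$$
By Step 1, the second map of (5.1) is an equivalence after applying $(-)^{tH}$. By (5.2), $\mathrm{Fr}(1-\chi)$ is therefore $p^r$ times a unit in $\pi_0\mathrm{TC}(U)^{tH}$. By Step 3 it maps to zero in $\pi_0\Lambda_{k+1}^{tH}$.

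Thus the $\mathbf E_\infty$-ring $\Lambda_{k+1}^{tH}$ is rationally trivial. A rationally trivial $\mathbf E_\infty$-ring is $K(n)$-acyclic for all finite $n$ [MNN], and hence $T(n)$-acyclic. As $\Lambda_{k+1}^{tH}$ is $L_2^f$-local, it is zero. ∎

**Corollary 5.1.2.** *The map $J\otimes\Lambda\to(J\otimes\Lambda_k)^{hG_k}$ is an equivalence for every $k$.*

*Proof.* By Proposition 5.1.1, $H$-fixed points agree with $H$-orbits for both $\Lambda_{k+1}$ and $J\otimes\Lambda_{k+1}$. Hence $J\otimes\Lambda_k\simeq(J\otimes\Lambda_{k+1})^{hH}$, compatibly with the residual action. Now induct on $k$. ∎

# Part III. Computations

## 6. The gap

For $B=\ell$ or $B=\mathbb Z_p$, let
$$W(B)=\mathrm{fib}\big(\mathrm{THH}(B^{h\mathbb Z})\to\mathrm{THH}(B)^{h\mathbb Z}\big),\qquad Y(B)=\mathrm{TC}(W(B)).$$
Thus $Y(B)$ is the fiber of the coassembly map for $\mathrm{TC}$. Put
$$N=\mathrm{fib}\big(Y(\ell)\to Y(\mathbb Z_p)\big).$$
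We bound $C^fN$ from above and $N$ from below.

### 6.1. The upper bound

We use the cyclotomic $t$-structure of [AN], and the following known boundedness statements.

- $V\otimes\mathrm{THH}(B)$ is bounded for both $B$ ([BM], [AR], [HW]).
- $V\otimes\mathrm{THH}(\ell^{h\mathbb Z})$ is bounded [BHLS, §7].
- $V(1)\otimes\mathrm{THH}(\mathbb Z_p^{B\mathbb Z})$ is bounded [BHLS, Theorem C].

Hence $V\otimes W(B)$ is bounded.

**Lemma 6.1.1.** *Let $F$ be the fiber of $\varphi\colon\mathrm{THH}(B^{h\mathbb Z})\to\mathrm{THH}(B^{h\mathbb Z})^{tC_p}$. Then $V\otimes F$ is $(d-3)$-truncated.*

*Proof.* For $B=\ell$, Lee and Levy prove that $V(1)\otimes F$ is $(2p-3)$-truncated [LL, Theorem 1.3]. This suffices, since $(2p-3)+(2p^2-1)=d-3$.

For $B=\mathbb Z_p$, recall from [BM] that $\pi_*\mathrm{THH}(\mathbb Z_p)/p=\mathbb F_p[\mu]\{1,\xi\}$, where $|\mu|=2p$, $|\xi|=2p-1$, and $\varphi(\mu)$ is invertible. By Theorem 2.3.1(1), $\pi_*\mathrm{THH}(\mathbb Z_p^{B\mathbb Z})/p$ is a free $\mathbb F_p[\mu]$-module on generators of degree at most $2p-1$.

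Cyclotomic boundedness implies that $V(1)\otimes F$ is bounded above [AN, Proposition 2.25]. Since $F$ is a $\mathbb Z$-module, $F/p$ is a retract of $V(1)\otimes F$, so it is bounded above too. Hence $\varphi/p$ is the localization that inverts $\mu$. It follows that $F/p$ is $(-2)$-truncated, which gives the claim. ∎

Let $a\colon S^{-\lambda}\to S^0$ be the Euler class. Say that $a$ is *nilpotent* on a spectrum $Z$ with $\mathbb T$-action if $a^r\otimes Z$ is equivariantly null for some $r$. Such $Z$ form a thick subcategory. The following lemma is closely related to the results of [BHLS, §2].

**Lemma 6.1.2.** *Let $Z$ be a bounded cyclotomic spectrum on which $p$ is nilpotent. Then $a$ is nilpotent on $Z^{tC_p}$, for the residual circle action.*

*Proof.* We may assume that $Z$ lies in the heart. It is then a module over $\mathbb Z$ with the trivial cyclotomic structure [AN, §6]. So $Z^{tC_p}$ is an equivariant $\mathbb Z^{tC_p}$-module. On such a module the Thom isomorphism identifies $a$ with multiplication by $pt\in\pi_{-2}(\mathbb Z^{tC_p})^{h\mathbb T}$, which is nilpotent on $Z^{tC_p}$. ∎

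**Proposition 6.1.3.** *The spectrum $C^fY(B)$ is $(-3)$-truncated. Hence so is $C^fN$.*

*Proof.* Put $Z=V\otimes W(B)$ and $Z_j=(e_j-e_{j+1})Z$. By Theorem 2.3.1, we have $Z=\bigoplus_{j\ge0}Z_j$ and $Z_0^{tC_p}=0$, and the Frobenius restricts to maps $Z_j\to Z_{j+1}^{tC_p}$. The fiber $F_j$ of this last map is a retract of $V\otimes F$, so it is $(d-3)$-truncated. Consider
$$Y'=\mathrm{fib}\Big(\varphi-\mathrm{can}\colon\bigoplus_{j\ge0}Z_j^{h\mathbb T}\to\bigoplus_{j\ge1}Z_j^{t\mathbb T}\Big).$$
Filter $Y'$ by restricting to $j\le m$ in the source and $j\le m+1$ in the target. The graded pieces are the spectra $F_m^{h\mathbb T}$. Hence $Y'$ is $(d-3)$-truncated.

We claim that $Y'\to\mathrm{TC}(Z)$ is an equivalence. For a family of equivariant maps $X_\bullet=(X_j\to X)_{j\ge0}$, define
$$Q(X_\bullet)=\mathrm{cofib}\Big(\bigoplus_jX_j^{h\mathbb T}\to X^{h\mathbb T}\Big).$$
Let $Q^h$ and $Q^t$ be its values on $(Z_j\to Z)$ and $(Z_{j+1}^{tC_p}\to Z^{tC_p})$. We must show that $\varphi-\mathrm{can}\colon Q^h\to Q^t$ is an equivalence. The map $\mathrm{can}$ is an equivalence, since homotopy orbits commute with sums. So it suffices to show that $\varphi$ is zero on homotopy groups.

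The Euler class induces natural maps
$$a^n\colon Q(S^{-n\lambda}\otimes X_\bullet)\to Q(X_\bullet).$$
Their cofibers are built from shifts of the cofiber of $\bigoplus_jX_j\to X$. They are therefore equivalences for the first family. For the second family, Lemma 6.1.2 gives an $r$ such that $a^r$ is null on $Z^{tC_p}$, and hence on all of its retracts $Z_{j+1}^{tC_p}$. So $a^{2r}$ induces the zero map into $\pi_*Q^t$. Naturality of $a^{2r}$ with respect to $\varphi$ proves the claim.

Thus $V\otimes Y(B)=\mathrm{TC}(Z)$ is $(d-3)$-truncated, and Lemma 2.1.1 finishes the proof. ∎

### 6.2. The relative term

Following Levy [Le], we use the theorem of Land and Tamme to replace $B^{h\mathbb Z}$ by connective rings.

**Lemma 6.2.1.** *Let $A$ be a $(-1)$-connective $\mathbf E_\infty$-ring. If the $A$-modules $M$ and $M'$ are $m$-connective and $m'$-connective, then $M\otimes_AM'$ is $(m+m')$-connective.*

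*Proof.* Assume $m=0$, and consider the $t$-structure on $A$-modules generated by $A$. In the truncation sequence $M_{\ge0}\to M\to M_{<0}$, the first term has $(-1)$-connective underlying spectrum. So $\pi_iM_{<0}=0$ for $i<0$. These groups also vanish for $i\ge0$, by the definition of the $t$-structure. Hence $M$ is built from $A$ by colimits and extensions, and $M\otimes_AM'$ is built in the same way from $M'$. ∎

**Proposition 6.2.2.** *The spectrum $N$ is $(2p-3)$-connective and $K(1)$-acyclic.*

*Proof.* Write $B^{h\mathbb Z}=B\times_{B\times B}B$. The main theorem of [LT] gives a natural ring $O(B)$, with underlying spectrum $B\otimes_{B^{h\mathbb Z}}B$, and a natural ring map $O(B)\to B\times B$. They have the property that
$$E(B^{h\mathbb Z})\simeq E(B)\times_{E(O(B))}E(B)$$
for every localizing invariant $E$. The fiber of the coassembly map for $E$ is therefore
$$\Sigma^{-1}\mathrm{fib}\big(E(O(B))\to E(B\times B)\big).$$
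In particular, $\Sigma N$ is the total fiber of $\mathrm{TC}$ applied to the square
$$\begin{array}{ccc}O(\ell)&\to&\ell\times\ell\\ \downarrow&&\downarrow\\ O(\mathbb Z_p)&\to&\mathbb Z_p\times\mathbb Z_p.\end{array}\tag{6.1}$$

By Lemma 6.2.1, these four rings are connective. We check that the left vertical map, like the right one, has $(2p-2)$-connective fiber. Put $A=\ell^{h\mathbb Z}$ and $A'=\mathbb Z_p^{B\mathbb Z}$, and factor the map as
$$\ell\otimes_A\ell\to\mathbb Z_p\otimes_A\mathbb Z_p=(\mathbb Z_p\otimes_AA')\otimes_{A'}\mathbb Z_p\to\mathbb Z_p\otimes_{A'}\mathbb Z_p.$$
Lemma 6.2.1 handles the first map directly. It also handles the second, because the fiber of $\mathbb Z_p\otimes_AA'\to\mathbb Z_p$ is $\mathbb Z_p\otimes_A(A'/A)$, and $A'/A$ is $(2p-2)$-connective.

A map of connective rings with $m$-connective fiber, for $m\ge1$, has $(m+1)$-connective relative $K$-theory. By the Dundas–Goodwillie–McCarthy theorem the same holds for relative $\mathrm{TC}$. So $\Sigma N$ is the fiber of a map between $(2p-1)$-connective spectra, and $N$ is $(2p-3)$-connective.

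For the second assertion we use [DR, §0.4]. It gives, for connective $\mathbf E_1$-rings $R$ and odd $p$, a natural equivalence
$$\mathrm{fib}\big(L_{K(1)}\mathrm{TC}(R)\to L_{K(1)}\mathrm{TC}(\pi_0R)\big)\simeq L_{K(1)}\Sigma\,\mathrm{THH}(R)_{h\mathbb T}.$$
The vertical maps in (6.1) are isomorphisms on $\pi_0$. It therefore suffices to show that the total fiber of $\mathrm{THH}$ on (6.1) is $K(1)$-acyclic. This follows if $W(\ell)$ and $W(\mathbb Z_p)$ are $K(1)$-acyclic.

The spectrum $W(\mathbb Z_p)$ is a $\mathbb Z$-module, so it is $K(1)$-acyclic. For $W(\ell)$, recall that $L_{K(1)}\mathrm{THH}(\ell)\simeq L_{K(1)}\ell$ [McS]. Thus both $\mathrm{THH}(\ell^{h\mathbb Z})$ and $\mathrm{THH}(\ell)^{h\mathbb Z}$ localize to $L_{K(1)}S$, and the map between them is unital. ∎

### 6.3. Proof of Theorem B

**Proposition 6.3.1.** *We have $\pi_i(J\otimes\Lambda)=0$ for $-1\le i\le2p-5$.*

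*Proof.* The spectrum $Y(\mathbb Z_p)$ is a $K(\mathbb Z)$-module, so it is $T(2)$-acyclic [Mi]. Hence
$$N\to\mathrm{TC}(\ell^{h\mathbb Z})\to\mathrm{TC}(\ell)^{h\mathbb Z}$$
is a $T(2)$-local fiber sequence. By Theorem 2.2.1(3) and (4), $N$ is $K(2)$-acyclic and $J\otimes N\simeq J\otimes\Lambda$.

Let $N'=\mathrm{fib}(N\to N[1/p])$. By Proposition 6.2.2, it is $(2p-4)$-connective. It is acyclic for $K(0)$, $K(1)$ and $K(2)$, so $L_2N'=0$. Therefore
$$J\otimes\Lambda\simeq J\otimes N'\simeq L_2^fN'.$$
Since $C^fN'=C^fN$, we obtain a cofiber sequence
$$N'\to J\otimes\Lambda\to\Sigma C^fN.$$
The first term is $(2p-4)$-connective, and the last is $(-2)$-truncated by Proposition 6.1.3. ∎

Theorem B follows from Proposition 6.3.1 and the case $P=S$ of Theorem C.

## 7. Invertible spectra

### 7.1. Calculation of $\mathrm{Pic}(L_2^f\mathrm{Sp})$

*Proof of Theorem A.* The suspensions of $L_2^fS$ are distinguished by rational homology. Let $P$ be an invertible $L_2^f$-local spectrum. Since $2p-2>6$, the theorem of Hovey and Sadofsky lets us assume, after a suspension, that $L_2P\simeq L_2S$. A choice of such an equivalence gives a class $x\in\pi_0\mathfrak g(L_2^fS)$.

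By Theorem 2.2.1(2) and (4), $\mathrm{colim}\,J\otimes\Lambda_k=0$. Comparison Tool 3.2.2, Corollary 5.1.2 and Proposition 6.3.1 now give
$$\mathrm{colim}_k\ \pi_0\,\mathfrak g(\Lambda_k)^{hG_k}\cong\pi_{-1}(J\otimes\Lambda)=0.$$
So $x$ maps to zero in $\pi_0\,\mathfrak g(\Lambda_k)^{hG_k}$ for some $k$. It follows that $P$ maps to zero in $\pi_0\,\mathfrak{pic}(\Lambda_k)^{hG_k}$. This means that $P\otimes\Lambda_k\simeq\Lambda_k$ equivariantly. As $P$ is dualizable, taking homotopy fixed points gives $P\otimes\Lambda\simeq\Lambda$.

Theorem C and Proposition 6.3.1 then give
$$\pi_{-1}(J\otimes P)\subset\pi_{-1}(J\otimes P\otimes\Lambda)\cong\pi_{-1}(J\otimes\Lambda)=0.$$
Hence the generator of $\pi_0L_2P$ lifts to a map $f\colon L_2^fS\to P$, which is an $L_2$-equivalence.

The cofiber of $f$ is dualizable in $L_2^f\mathrm{Sp}$. Its endomorphism ring is therefore $K(i)$-acyclic, and hence $T(i)$-acyclic, for $i=0,1,2$. Being $L_2^f$-local, this ring is zero. Thus $f$ is an equivalence. ∎

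**Corollary 7.1.1.** *Let $p\ge5$, and let $X$ be a finite $p$-local spectrum such that $K(2)_*X$ has rank one. Then there are an integer $m$, a finite $p$-local spectrum $X'$, and maps $S^m\leftarrow X'\to X$ whose cofibers have type at least $3$.*

*Proof.* The evaluation $X\otimes X^\vee\to S$ is a $K(2)$-equivalence of finite spectra, so it is an $L_2^f$-equivalence. Thus $L_2^fX$ is invertible, and Theorem A gives $L_2^fX\simeq L_2^fS^m$. The Verdier quotient of finite $p$-local spectra by those of type at least $3$ embeds fully faithfully in $L_2^f\mathrm{Sp}$. The equivalence is therefore represented by a roof of the stated form. ∎
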